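\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sT}{\mathsf T}
\newcommand{\BUC}{\mathrm{BUC}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Global solutions of $q$-Gaussian $\Phi^{p+1}_d$ equations\\ in the full subcritical regime}
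\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the equation $(\partial_t-\Delta+1)\varphi=-P(\varphi)+\zeta$ on $\R_+\times\R^d$, driven by a singular $q$-Gaussian noise with $-1<q<1$, for every odd polynomial $P$ with positive leading coefficient and throughout the subcritical regime. The renormalized solutions converge in operator norm, as distributions, on every bounded time interval. They obey a bound that is uniform in space and independent of the initial condition. The result covers the noncommutative $\Phi^4_{4-\delta}$ and $\Phi^6_{3-\delta}$ equations for all $\delta>0$, where the number of divergent terms grows without bound as $\delta\to0$. We also identify the form of the counterterms. The main tool is an operator-norm Khintchine inequality in which the coefficients may be arbitrary bounded functions of the past of the noise.

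\medskip
\noindent\textbf{Keyphrases:} free probability, $q$-Gaussian processes, singular stochastic partial differential equations, renormalization, coming down from infinity
\end{abstract}

\tableofcontents

\section{Introduction}

Stochastic quantization describes a Euclidean field theory through a nonlinear heat equation with random forcing. When the field is an $N\times N$ matrix and $N$ tends to infinity, the forcing becomes a semicircular noise, and the unknown takes values in an operator algebra. This description of large-$N$ limits goes back to Greensite--Halpern \cite{GH} and Douglas \cite{Douglas}. Semicircular noise is the case $q=0$ of the $q$-Gaussian noises of Bo\.zejko and Speicher \cite{BS,BKS}, which interpolate between fermions and bosons.

In the interesting cases the solution is a distribution, and the equation must be renormalized. Chandra, Hairer, and Peev \cite{CHP} recently extended regularity structures to this setting and solved the $q$-Gaussian $\Phi^4_3$ equation locally in time on the torus. They isolated a difficulty with no commutative counterpart. Control of the renormalized square of the linear solution $X$ does not give control of a product $XvX$, because $v$ cannot be moved out of the way. For this reason they replaced the $\mathrm C^*$-algebra of the noise with a smaller Banach algebra.

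That replacement has a price. The damping provided by a term such as $-\varphi^3$ is a matter of spectral theory, and it is visible in the $\mathrm C^*$-norm. This leaves the following problem: can these equations be renormalized and solved in the $\mathrm C^*$-algebra itself, for all time, in the whole range of regularities in which their classical counterparts make sense? We show that they can. We use the fact that the operator $v$ above is adapted, and hence is close to an operator independent of the small-scale part of $X$.

\bigskip
\noindent\textbf{Organization of paper.} Subsection \ref{ss.classical} recalls the classical theory, subsection \ref{ss.noise} introduces the noise and the counterterms, and subsection \ref{ss.results} states the results. Section \ref{s.ren} constructs the counterterms and bounds each order of the perturbative expansion. Section \ref{s.apriori} turns those bounds into global estimates that do not depend on the regularization. Section \ref{s.examples} applies the estimates to mollified noises. The Khintchine inequality is proven in appendix \ref{app}.

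\subsection{Classical subcritical equations}\label{ss.classical}

Let $P$ have degree $p$, and suppose the solution $X$ of the linear equation has covariance of order $|z|^{-4\alpha_0}$ near the origin. Here $z=(t,x)\in\R^{1+d}$ and $|z|:=|t|^{1/2}+|x|$. Two conditions govern the classical theory:
\begin{equation}\label{eq.subcritical}
(p-1)\alpha_0<1\qquad\text{and}\qquad p\alpha_0<\frac{d+2}{4}.
\end{equation}
The first says that the nonlinearity becomes small under parabolic zooming. The second says that the $p$th power of the covariance is locally integrable, so that the $p$th Wick power of $X$ exists. We call \eqref{eq.subcritical} the \textbf{full subcritical regime}.

Local solutions in this regime are provided by regularity structures \cite{Hairer,BHZ,CH,BCCH}. Renormalization group approaches were developed by Kupiainen \cite{Kupiainen} and Duch \cite{Duch}. Bounds independent of the initial condition are due to Mourrat--Weber \cite{MW} and Moinat--Weber \cite{MoW} for $\Phi^4_3$, and to Chandra--Moinat--Weber \cite{CMW} for the cubic equation in the full subcritical regime. Please see also \cite{DGR,CG}.

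\subsection{$q$-Gaussian noise}\label{ss.noise}

Fix $q\in(-1,1)$. The \textbf{$q$-Fock space} $\cF_q(\fh)$ of a real Hilbert space $\fh$ is the completion of $\bigoplus_{n\ge0}\fh_{\mathbb C}^{\otimes n}$ for the inner product in which the summands are orthogonal and
\[
\langle f_1\otimes\dots\otimes f_n,g_1\otimes\dots\otimes g_n\rangle=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\prod_j\langle f_j,g_{\sigma(j)}\rangle .
\]
Write $\xi(f)$ for the sum of the left creation operator of $f\in\fh$ and its adjoint, and $\cA(\fh)$ for the unital $\mathrm C^*$-algebra generated by these operators. We use the following facts from \cite{BS,BKS}.
\begin{itemize}
\item We have $\norm{\xi(f)}\le2(1-|q|)^{-1/2}\norm f$. The vacuum state $\tau$ is a faithful trace. It obeys the \textbf{Wick formula} $\tau(\xi(f_1)\cdots\xi(f_n))=\sum_\pi q^{\mathrm{cr}(\pi)}\prod_{\{i,j\}\in\pi}\langle f_i,f_j\rangle$, where $\pi$ runs over pairings and $\mathrm{cr}$ counts crossings.
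\item The \textbf{Wick word} with letters $f_1,\dots,f_n$ is the element of $\cA(\fh)$ sending the vacuum to $f_1\otimes\dots\otimes f_n$. It is a linear combination of products in which each letter appears once, as a creation or annihilation operator, with all creation operators on the left. A monomial $\xi(f_1)\cdots\xi(f_n)$ is a linear combination of Wick words in subsequences of its letters, and conversely.
\item For a closed subspace $\fk\subseteq\fh$, there is a trace-preserving conditional expectation $\E_\fk\colon\cA(\fh)\to\cA(\fk)$. It acts on a Wick word by projecting each letter onto $\fk$.
\end{itemize}

From now on, $\fh:=L^2(\R^{1+d})$, $\fh_t:=L^2((-\infty,t]\times\R^d)$, $\cA:=\cA(\fh)$, $\cA_t:=\cA(\fh_t)$, and $\E_t:=\E_{\fh_t}$. A function $\psi$ of space-time is \textbf{adapted} if $\psi(t,x)\in\cA_t$ for all $(t,x)$ in its domain.

\begin{definition}\label{def.contracted}
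Let $(e_j)$ be the standard basis of $\ell^2$. A \textbf{contracted monomial} of degree $m$ is a map $\sT\colon\cA^m\to\cA$ of the form
\[
\sT(v_1,\dots,v_m)=\E_\fh[w_0v_1w_1\cdots v_mw_m],
\]
where $w_0,\dots,w_m\in\cA(\fh\oplus\ell^2)$ are (possibly empty) monomials in the operators $\xi(e_j)$. A \textbf{contracted polynomial} is a real linear combination of maps $v\mapsto\sT(v,\dots,v)$. It is \textbf{odd} if only odd degrees occur.
\end{definition}

Ordinary real polynomials are contracted polynomials. So is $\Delta_qv:=\E_\fh[\xi(e_1)v\xi(e_1)]$, which multiplies Wick words of length $n$ by $q^n$.

\begin{assumption}\label{ass}
$P$ is a real odd polynomial of degree $p\ge3$ with leading coefficient $\lambda>0$, and $\alpha_0\in\R$ satisfies \eqref{eq.subcritical}. The kernel $K\colon\R^{1+d}\setminus\{0\}\to\R$ is smooth, is even in $x$, vanishes for $t\le0$, and satisfies
\[
|\partial_t^i\partial_x^bK(z)|\le c_{i,b,N}\,|z|^{-\frac{d+2}{2}-2\alpha_0-2i-|b|}(1+|z|)^{-N}\qquad\text{for all }i,b,N.
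\]
We fix an irrational $\alpha>\max\{\alpha_0,0\}$ that still satisfies \eqref{eq.subcritical}.
\end{assumption}

Write $S_t:=e^{t(\Delta-1)}$, and let $G(t,x)$ be its kernel, extended by zero to $t\le0$. White noise corresponds to $K=G$ and $\alpha_0=(d-2)/4$. Let $\BUC$ be the space of bounded, uniformly continuous functions $\R^d\to\cA$. We write $\mathcal C^{-2\alpha}$ for its completion in the Besov--H\"older norm
\[
\norm u_{-2\alpha}:=\sup_{0<r\le1}r^\alpha\sup_{x\in\R^d}\norm{S_ru(x)}.
\]
Here and below, the norm on $\cA$ is the operator norm.

\subsection{Noncommutative subcritical equations}\label{ss.results}

A \textbf{mollifier} is a smooth real function $\rho$ supported in $[0,1]\times[-1,1]^d$ that is even in $x$ and has integral one. Put $\rho_\varepsilon(t,x):=\varepsilon^{-1-d/2}\rho(t/\varepsilon,x/\sqrt\varepsilon)$ and
\[
X^\varepsilon(z):=\xi\big((\rho_\varepsilon*K)(z-\cdot)\big),\qquad\zeta^\varepsilon:=(\partial_t-\Delta+1)X^\varepsilon .
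\]
We study mild solutions in $C(\R_+;\BUC)$ of
\begin{equation}\label{eq.main}
\begin{cases}
(\partial_t-\Delta+1)\varphi^\varepsilon=-P(\varphi^\varepsilon)+C^\varepsilon(\varphi^\varepsilon)+\zeta^\varepsilon,\\
\varphi^\varepsilon(0)=X^\varepsilon(0)+u.
\end{cases}
\end{equation}
Call $u\in\BUC$ \textbf{admissible} if its values are self-adjoint elements of $\cA_0$.

\begin{theorem}[Global solutions in the full subcritical regime]\label{thm.main}
Under Assumption \ref{ass}, there are odd contracted polynomials $C^\varepsilon$ $(0<\varepsilon\le1/16)$ of degree at most $p-2$, all lying in one finite-dimensional space, with the following properties.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item For every admissible $u$, equation \eqref{eq.main} has a unique global solution, and
\[
\norm{\varphi^\varepsilon(t)}_{-2\alpha}\le c\,\big(1+t^{-1/(p-1)}\big)\qquad(t>0),
\]
where $c$ is independent of $\varepsilon$, $u$, and $t$.
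\item If, in addition, $u$ has four bounded continuous derivatives, then $\varphi^\varepsilon$ converges in $C([0,T];\mathcal C^{-2\alpha})$ as $\varepsilon\to0$, for every $T<\infty$. The limit is bounded on $\R_+$, does not depend on $\rho$, and is a locally Lipschitz function of $u\in C^4$ on each interval $[0,T]$.
\end{enumerate}
\end{theorem}

\begin{corollary}[The $q$-Gaussian $\Phi^4_{4-\delta}$ equation]\label{cor}
Let $d=4$, $\delta>0$, and $\lambda>0$. There are an integer $J$ and real constants $c_{j,\varepsilon}$ such that the conclusions of Theorem \ref{thm.main} hold for
\[
(\partial_t-\Delta+1)\varphi^\varepsilon=-\lambda(\varphi^\varepsilon)^3+\sum_{j=0}^Jc_{j,\varepsilon}\Delta_q^j\varphi^\varepsilon+\rho_\varepsilon*(\partial_t-\Delta+1)^{-\delta/4}\xi .
\]
\end{corollary}

Let us compare these statements with earlier work. The closest result is the $\Phi^4_3$ theorem of \cite{CHP}, which concerns $p=3$ and $\alpha_0=1/4$ and is local in time. That paper also treats the analytic and probabilistic parts of the local theory in considerable generality, but it leaves the derivation of general renormalized equations to future work. Theorem \ref{thm.main} supplies such equations for odd polynomial nonlinearities and solves them globally on the whole space. Its main content lies in the range $p\alpha_0\ge1$. There, the $p$th power of the heat extension of a general element of $\mathcal C^{-2\alpha}$ need not be integrable in time, so one cannot argue by restarting the equation from its current value.

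The bound in (i) passes to the limit, which shows that the nonlinear damping survives renormalization. The theorem also has limits. We prove convergence only for smooth perturbations of the stationary linear solution, and we do not match the finite parts of our counterterms with those of \cite{CHP}. The endpoints $q=\pm1$ are excluded because Theorem \ref{thm.Kh} below fails there.

Several ideas in the proof come from the classical theory. The effective force and the order of the induction in section \ref{s.ren} follow \cite{Kupiainen,Duch}. Comparing the true nonlinearity with a truncated effective force follows \cite{DGR}. The use of a maximum principle at a scale adapted to the size of the solution follows \cite{MoW,CMW,CG}, and the successive freezing of an adapted input is a form of stochastic sewing \cite{Le}. On the noncommutative side, Biane and Speicher \cite{BiS} discovered that adaptedness yields operator-norm bounds for free stochastic integrals. Theorem \ref{thm.Kh} is a relative of the inequalities in \cite{Boz99,Nou}, and for $q=0$ it is a case of the amalgamated Voiculescu inequality (vid.\ \cite{JPX}).

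\section{Renormalization in operator norm}\label{s.ren}

\subsection{Independence over the past}

Let $\fk$ and $\fh'$ be orthogonal closed subspaces of $\fh$. An operator has \textbf{degree at most $L$ in $\fh'$ over $\fk$} if it lies in the norm-closed span of the monomials $\xi(f_1)\cdots\xi(f_n)$ in which at most $L$ letters belong to $\fh'$ and the others belong to $\fk$. There is no restriction on the number of letters from $\fk$.

\begin{theorem}[Khintchine inequality over the past]\label{thm.Kh}
There is a constant $c_q$ with the following property. Let $\fk,\fh^1,\dots,\fh^N$ be mutually orthogonal closed subspaces of $\fh$. If $y_i$ has degree at most $L$ in $\fh^i$ over $\fk$ and $\E_\fk y_i=0$ for each $i$, then
\[
\Big\|\sum_{i=1}^Ny_i\Big\|\le c_q(2L+1)\Big(\sum_{i=1}^N\norm{y_i}^2\Big)^{1/2}.
\]
\end{theorem}

The proof is in appendix \ref{app}. We also need to know what conditional expectations look like.

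\begin{lemma}\label{lem.contract}
Let $\fk\subseteq\fh$ be a closed subspace.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Contracted monomials map $\cA(\fk)^m$ into $\cA(\fk)$. The degree over $\fk$ of the output is at most the sum of the degrees of the inputs. Compositions of contracted monomials are contracted monomials.
\item Let $w$ be a product of $v_1,\dots,v_m\in\cA(\fk)$, in this order, interspersed with $\xi(f_1),\dots,\xi(f_r)$, where $f_j\in(\fh\oplus\ell^2)\ominus\fk$. Then
\[
\E_\fk w=\sum_\pi\prod_{\{i,j\}\in\pi}\langle f_i,f_j\rangle\;\sT_\pi(v_1,\dots,v_m).
\]
Here $\pi$ runs over the pairings of $\{1,\dots,r\}$, and the contracted monomial $\sT_\pi$ depends only on $\pi$ and the positions of the factors.
\end{enumerate}
\end{lemma}

\begin{proof}
By density, we may take the inputs to be monomials. Expansion in Wick words then gives the first two claims of (i). For the third, use disjoint sets of vectors $e_j$ for the monomials being composed, and integrate these sets out one at a time. For (ii), define $\sT_\pi$ by replacing both vectors of the $j$th pair of $\pi$ with $e_j$. Both sides lie in $\cA(\fk)$. By the Wick formula, they have the same trace against every monomial in $\cA(\fk)$.
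\end{proof}

\subsection{Scales and norms}

The letters $\ell$ and $h$ denote elements of the set of \textbf{scales} $\D:=\{4^{-j}:j\ge0\}$. Put $B_r:=[0,r]\times[-\sqrt r,\sqrt r]^d$. Fix a smooth function $\Theta\colon\R^{1+d}\to[0,1]$ that is even in $x$, equals one near zero, and is supported in $[-1,1]^{1+d}$. Define
\[
\Theta_\ell(t,x):=\Theta(t/\ell,x/\sqrt\ell),\qquad G_{<\ell}:=\Theta_\ell G,\qquad G_\ell:=G_{<4\ell}-G_{<\ell}.
\]
Then $\norm{G_{<\ell}}_{L^1}\le\ell$. Also, $G_\ell$ is smooth, is supported in $B_{4\ell}$, and satisfies $\partial_t^i\partial_x^bG_\ell=O(\ell^{-d/2-i-|b|/2})$.

\begin{notation}[Regularized noises]
Let $\cK$ be the real vector space of families $k=(k_\ell)_{\ell\in\D}$ of Schwartz functions on $\R^{1+d}$ with the following properties. Only finitely many $k_\ell$ are nonzero, each is even in $x$ and vanishes for $t\le0$, and $k_\ell$ is supported in $B_{4\ell}$ when $\ell<1$. Put
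\[
[k]:=\sup_\ell\max_{i\le1,\,|b|\le2}\ell^{\alpha+i+|b|/2}\norm{\partial_t^i\partial_x^bk_\ell}_{L^2},\qquad X_\ell(z):=\xi(k_\ell(z-\cdot)).
\]
We write $X_{<\ell}$, $X_{\ge\ell}$, and $X$ for the sums of the $X_{\ell'}$ over $\ell'<\ell$, over $\ell'\ge\ell$, and over all $\ell'$.
\end{notation}

Until the end of section \ref{s.apriori}, fix $M\ge1$ and assume $[k]\le M$. Constants implicit in $\lesssim$ may depend on $q,d,P,\alpha,M$ and on the order of perturbation theory under discussion, but on nothing else. In particular, they do not depend on the number of nonzero $k_\ell$.

\begin{notation}[Norms]
All $\cA$-valued functions below live on $\R_+\times\R^d$ and are extended by zero inside convolutions. A \textbf{box} is the product of a time interval with a cube or with $\R^d$; we identify an interval $I$ with $I\times\R^d$. An \textbf{$\ell$-cell} is a translate of $[0,\ell)\times[0,\sqrt\ell)^d$ by an element of $\ell\mathbb N_0\times\sqrt\ell\,\mathbb Z^d$. For a box $B$, put
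\begin{align*}
\norm\psi_{\ell,B}&:=\max_{|b|\le2}\ell^{|b|/2}\Big(\sup_B\norm{\partial_x^b\psi}+\ell\,\mathrm{Lip}_t(\partial_x^b\psi;B)\Big),\\
|f|_{\ell,B}&:=\sup_{Q}\ \sup_{|\eta|\le1}\ \frac1{|Q|}\Big\|\int_{Q\cap B}\eta f\Big\|.
\end{align*}
Here $\mathrm{Lip}_t$ is the Lipschitz constant in time, $Q$ runs over $\ell$-cells, and $\eta$ runs over measurable scalar functions. We omit $B$ when $B=\R_+\times\R^d$.
\end{notation}

The first norm increases with $\ell$, and the second decreases with $\ell$. Replacing $\ell$ with $4\ell$ changes either by a bounded factor. Directly from the definitions,
\begin{equation}\label{eq.basic}
\norm{X_\ell}_\ell+\norm{X_{\ge\ell}}_\ell\lesssim[k]\,\ell^{-\alpha}\qquad\text{and}\qquad\norm{G_\ell*f}_\ell\lesssim\ell\,|f|_\ell .
\end{equation}

\begin{remark}\label{rem.poly}
We identify a homogeneous polynomial map with its symmetric multilinear form. If a polynomial map of degree at most $L$ between normed spaces is bounded by $b$ on the unit ball, then its homogeneous parts and their multilinear forms have norms at most $c_Lb$, by interpolation and polarization. In particular, it is Lipschitz on the unit ball, with constant $c_L'b$.
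\end{remark}

\subsection{The effective force}

Let $C_1,C_2,\dots$ be odd contracted polynomials of degree at most $p-2$, to be chosen shortly. Put $N_1:=-P+C_1$ and $N_n:=C_n$ for $n\ge2$. For a bounded continuous $\psi$, the \textbf{effective force} $F_\ell[\psi]=\sum_{n\ge1}\theta^nF_\ell^n[\psi]$ is the unique formal power series in $\theta$ such that
\begin{equation}\label{eq.force}
F_\ell[\psi]=\sum_{n\ge1}\theta^nN_n\big(\psi+X_{<\ell}+G_{<\ell}*F_\ell[\psi]\big).
\end{equation}
Uniqueness gives, for $\ell\le1/4$, the identities of formal series
\begin{align}
F_{4\ell}[\psi]&=F_\ell\big[\psi+X_\ell+G_\ell*F_{4\ell}[\psi]\big],\label{eq.up}\\
F_\ell[\psi]&=F_{4\ell}\big[\psi-X_\ell-G_\ell*F_\ell[\psi]\big].\label{eq.down}
\end{align}
Write $F_\ell^{n,m}$, $N^{n,m}$, and $C^{n,m}$ for the parts of $F_\ell^n$, $N_n$, and $C_n$ that are homogeneous of degree $m$.

\begin{remark}[Structure and localization]\label{rem.structure}
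Iterate \eqref{eq.force} and use Lemma \ref{lem.contract}(i). This expresses $F_\ell^{n,m}[\psi](z)$ as a finite sum, indexed by trees, of integrals against products of kernels $G_{<\ell}$. Each integrand is a contracted monomial evaluated at $m$ values of $\psi$ and at some values of $X_{<\ell}$. The total number of arguments is odd and at most $(p-1)n+1$. All the points involved, and the supports of all the noise vectors involved, lie in $z-B_{R\ell}$ for some $R=R(n)$.

Consequently, a bound $|F_\ell^{n,m}[\psi_1,\dots,\psi_m]|_\ell\lesssim b\prod_j\norm{\psi_j}_\ell$ for adapted inputs can be localized. After increasing $R$, we may put $|\cdot|_{\ell,B}$ on the left and $\norm{\cdot}_{\ell,B^*}$ on the right, where $B^*$ extends the box $B$ by $R\ell$ into the past and by $R\sqrt\ell$ in space. The inputs then need only be adapted on $B^*\cap\{t\ge0\}$. Indeed, it suffices to stop them at the final time of $B$ and multiply them by a scalar cutoff.
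\end{remark}

Define
\[
\kappa:=1-(p-1)\alpha>0\qquad\text{and}\qquad\omega(n,m):=n\kappa-1+(m-1)\alpha .
\]
Since $\alpha$ is irrational, $\omega(n,m)=0$ only when $(n,m)=(1,p)$.

\begin{theorem}[Renormalization]\label{thm.ren}
The counterterms $C_n$ can be chosen so that
\begin{equation}\label{eq.ren}
|F_\ell^{n,m}[\psi]|_\ell\lesssim\ell^{\omega(n,m)}\norm\psi_\ell^m
\end{equation}
for all $n,m,\ell$ and all adapted $\psi$. They commute with the adjoint, vanish when $n\kappa\ge1$, lie in a finite-dimensional space independent of $k$, and are polynomial functions of $k$.
\end{theorem}

\begin{proof}
Say that $(n',m')$ \emph{precedes} $(n,m)$ if $n'<n$, or if $n'=n$ and $m'>m$. Only pairs with $m\le(p-1)n+1$ occur, so we may argue by induction. The counterterm $C^{n,m}$ contributes exactly $C^{n,m}(\psi)$ to $F_\ell^{n,m}[\psi]$, and all other counterterms appearing there belong to preceding pairs. Assume that those have been chosen and that \eqref{eq.ren} holds for preceding pairs at all scales. Put $\omega:=\omega(n,m)$ and
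\[
D_\ell:=F_{4\ell}^{n,m}-F_\ell^{n,m}\qquad(\ell\le1/4).
\]
This difference does not involve $C^{n,m}$.

\textbf{Step 1:} \emph{Bound $D_\ell$ at its own scale.} By \eqref{eq.up}, $D_\ell[\psi]$ is a finite linear combination of terms $F_\ell^{n',m'}[\psi_1,\dots,\psi_{m'}]$ with $(n',m')$ preceding $(n,m)$. Each $\psi_j$ is $\psi$, or $X_\ell$, or $G_\ell*F_{4\ell}^{n_j,m_j}[\psi]$ with $n_j<n$. In the first two cases, set $(n_j,m_j)=(0,1)$ and $(0,0)$, respectively. Then $\psi_j$ is adapted, and \eqref{eq.basic} gives
\[
\norm{\psi_j}_\ell\lesssim\ell^{n_j\kappa+(m_j-1)\alpha}\norm\psi_\ell^{m_j}.
\]
Since $n'+\sum_jn_j=n$ and $\sum_jm_j=m$,
\begin{equation}\label{eq.D}
|D_\ell[\psi]|_\ell\lesssim\ell^\omega\norm\psi_\ell^m .
\end{equation}
We shall use the polarized and localized forms of this bound.

\textbf{Step 2:} \emph{Identify the conditional mean of $D_\ell$.} Take $R$ as in Remark \ref{rem.structure}, large enough for $D_\ell$. Let $t_Q$ be the initial time of an $\ell$-cell $Q$, and call $Q$ \emph{interior} if $t_Q\ge R\ell$. Suppose that $Q$ is interior, $0\le s\le t_Q-R\ell$, and $\psi$ takes values in $\cA_s$. For $z\in Q$, the noise vectors in $D_\ell[\psi](z)$ are orthogonal to $\fh_s$, and the convolutions do not reach time zero. Lemma \ref{lem.contract}(ii) therefore gives
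\begin{equation}\label{eq.mean}
\E_sD_\ell[\psi](z)=\overline D_\ell[\psi](z):=\sum_{\sT}\int\sT\big(\psi(z-z_1),\dots,\psi(z-z_m)\big)\,\mu_{\sT}(dz_1,\dots,dz_m).
\end{equation}
The sum is over a finite set of contracted monomials that is independent of $k$ and $\ell$. The finite real measures $\mu_{\sT}$ are built from the kernels $G_{<\ell},G_{<4\ell}$ and the covariances of the noise. Thus, they are independent of $s,z,\psi$ and invariant under simultaneous spatial reflection of $z_1,\dots,z_m$. If $m$ is even, the number of noise arguments is odd, and $\overline D_\ell=0$.

Let $M_\ell(v)$ be the value of $\overline D_\ell$ at the constant function $v$. This is a contracted polynomial, homogeneous of degree $m$. Applying \eqref{eq.D} and \eqref{eq.mean} on cells far in the future, and using the density of $\bigcup_s\cA_s$, we obtain
\begin{equation}\label{eq.M}
\norm{M_\ell(v)}\lesssim\ell^\omega\norm v^m\qquad(v\in\cA).
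\end{equation}

\textbf{Step 3:} \emph{Show that if $\ell\le h$, $\psi$ is adapted, and $\norm\psi_h\le1$, then}
\begin{equation}\label{eq.gain}
|D_\ell[\psi]-M_\ell(\psi)|_h\lesssim\ell^\omega\Big((\ell/h)^{\frac{d+2}4}+1_{\{m\ge1\}}\,\ell/h\Big).
\end{equation}
Fix an $h$-cell $Q_0$ and a function $|\eta|\le1$. The cell $Q_0$ is the union of $\nu:=(h/\ell)^{1+d/2}$ cells $Q$ of scale $\ell$. Write $\langle f\rangle_Q:=|Q_0|^{-1}\int_Q\eta f$, so that $\norm{\langle f\rangle_Q}\le\nu^{-1}|f|_{\ell,Q}$.

The $\ell$-cells can be divided into boundedly many classes, within each of which the boxes $Q^*$ are disjoint. Theorem \ref{thm.Kh} therefore implies
\begin{equation}\label{eq.cells}
\Big\|\sum_{Q\in\mathcal Q}y_Q\Big\|\lesssim(\#\mathcal Q)^{1/2}\max_{Q\in\mathcal Q}\norm{y_Q}
\end{equation}
whenever there is an $s\in\R$ such that, for each $Q\in\mathcal Q$, we have $Q^*\subseteq\{t\ge s\}$, $\E_sy_Q=0$, and $y_Q$ has degree at most $(p-1)n+1$ in $L^2(Q^*)$ over $\fh_s$.

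If $m=0$, apply \eqref{eq.cells} with $s=-R\ell$ and $y_Q=\langle D_\ell\rangle_Q$, which is odd in the noise. The result is $\ell^\omega\nu^{-1/2}$, as required.

Now, let $m\ge1$. The cells that are not interior make up a fraction $O(\ell/h)$ of $Q_0$. By \eqref{eq.D} and \eqref{eq.M}, we may discard them. Write $\psi^s(t,x):=\psi(s,x)$. For an interior cell $Q$ and a scale $\delta\in[\ell,h]$, put
\[
s(\delta,Q):=\max\{0,\ \delta\lfloor t_Q/\delta\rfloor-R\ell\}.
\]
For $s=s(\ell,Q)$, we have $\norm{\psi-\psi^s}_{\ell,Q^*}\lesssim\ell/h$, and hence
\begin{equation}\label{eq.freeze}
|D_\ell[\psi]-D_\ell[\psi^s]|_{\ell,Q}\lesssim\ell^\omega\,\ell/h .
\end{equation}
Next, let $x_0$ be the spatial center of $Q$, and put $v:=\psi(s,x_0)$ and $w(x):=(x-x_0)\cdot\nabla\psi(s,x_0)$. Then $\norm w_{\ell,Q^*}\lesssim(\ell/h)^{1/2}$ and $\norm{\psi^s-v-w}_{\ell,Q^*}\lesssim\ell/h$. Up to an error $O(\ell^\omega\ell/h)$ in $|\cdot|_{\ell,Q}$, the function $\overline D_\ell[\psi^s]$ is therefore equal to
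\[
\overline D_\ell[v,\dots,v]+m\overline D_\ell[w,v,\dots,v]=M_\ell(v,\dots,v)+mM_\ell(w(x),v,\dots,v).
\]
The equality holds because the first spatial moments of $\mu_{\sT}$ vanish. By \eqref{eq.M}, $M_\ell(\psi)$ has the same expansion on $Q$. Thus,
\begin{equation}\label{eq.local}
|\overline D_\ell[\psi^s]-M_\ell(\psi)|_{\ell,Q}\lesssim\ell^\omega\,\ell/h .
\end{equation}

In view of \eqref{eq.freeze} and \eqref{eq.local}, it remains to bound $\Sigma_\ell$, where
\[
\Sigma_\delta:=\sum_{Q\subseteq Q_0\text{ interior}}\big\langle(D_\ell-\overline D_\ell)[\psi^{s(\delta,Q)}]\big\rangle_Q .
\]
The time $s(h,Q)$ is the same for all $Q\subseteq Q_0$, so \eqref{eq.mean} and \eqref{eq.cells} give $\norm{\Sigma_h}\lesssim\ell^\omega\nu^{-1/2}$. For $\delta<h$, cut $Q_0$ into $h/\delta$ time slabs of thickness $\delta$. Within one slab, $s:=s(\delta,Q)$ and $s':=s(4\delta,Q)$ are constant, and $0\le s-s'\le4\delta$. Both $\psi^s$ and $\psi^{s'}$ take values in $\cA_s$, and $\norm{\psi^s-\psi^{s'}}_\ell\lesssim\delta/h$. Hence, \eqref{eq.cells} applies in each slab to the terms of $\Sigma_\delta-\Sigma_{4\delta}$, and
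\[
\norm{\Sigma_\delta-\Sigma_{4\delta}}\lesssim\frac h\delta\cdot\Big(\frac{\nu\delta}h\Big)^{1/2}\cdot\frac{\ell^\omega}{\nu}\cdot\frac\delta h=\ell^\omega\nu^{-1/2}\Big(\frac\delta h\Big)^{1/2}.
\]
Summing over $\delta$ proves \eqref{eq.gain}.

\textbf{Step 4:} \emph{Choose the counterterm and sum over scales.} For fixed $k$ and small $\ell$, we have $X_{<4\ell}=0$. Every term of $F_\ell^{n,m}[\psi]-N^{n,m}(\psi)$ or of $D_\ell[\psi]$ then contains a kernel of $L^1$ norm $O(\ell)$. Both functions are therefore bounded by $c(k)\ell\norm\psi_\infty^m$. It follows that $\sum_\ell M_\ell$ converges and that
\[
F_h^{n,m}[\psi]=N^{n,m}(\psi)+\sum_{\ell<h}D_\ell[\psi].
\]

If $\omega>0$, put $C^{n,m}:=0$. Then $N^{n,m}=0$, and \eqref{eq.ren} follows by summing \eqref{eq.D}. If $\omega=0$, put $C^{1,p}:=0$, so that $F_h^{1,p}[\psi]=-\lambda\psi^p$.

If $\omega<0$, then $n\kappa<1+\alpha$ and $m<p$. Put $C^{n,m}:=-\sum_{\ell\le1/4}M_\ell$. This vanishes unless $m$ is odd, in which case $n\kappa<1$ and $m\le p-2$. Writing $P_m$ for the part of $P$ of degree $m$, we have
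\[
F_h^{n,m}[\psi]=-1_{\{n=1\}}P_m(\psi)-\sum_{h\le\ell\le1/4}M_\ell(\psi)+\sum_{\ell<h}\big(D_\ell[\psi]-M_\ell(\psi)\big).
\]
The first two terms are $O(h^\omega\norm\psi_h^m)$ because $\omega<0$. So is the third, by \eqref{eq.gain}. Indeed, $\omega\ge-p\alpha>-(d+2)/4$, and $\omega+1\ge\kappa>0$ when $m\ge1$.

Finally, $M_\ell$ commutes with the adjoint and is a polynomial in $k$ of degree bounded independently of $\ell$, since the preceding counterterms have the stated properties. These properties pass to $C^{n,m}$.
\end{proof}

\section{Global estimates}\label{s.apriori}

\subsection{Setup and statement}

Take the counterterms of Theorem \ref{thm.ren}, and put $N:=\sum_nN_n$. For admissible $u$, consider
\begin{equation}\label{eq.mild}
\varphi(t)=S_tu+X(t)+(G*f)(t),\qquad f:=N(\varphi).
\end{equation}

\begin{theorem}[Estimates uniform in the regularization]\label{thm.uniform}
Equation \eqref{eq.mild} has a unique solution in $C(\R_+;\BUC)$. It is adapted and self-adjoint, and the following hold.
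\begin{enumerate}[label=(\roman*),font=\normalfont]
\item $\norm{\varphi(t)}_{-2\alpha}\lesssim1+t^{-1/(p-1)}$ for all $t>0$.
\item Let $\varphi'$ be the solution for another pair $(k',u')$ with $[k']\le M$, and suppose $\norm u_{C^4},\norm{u'}_{C^4}\le U$. Then $\sup_{t\ge0}\norm{\varphi(t)}_{-2\alpha}\le c(U)$, and
\[
\sup_{0\le t\le T}\norm{\varphi(t)-\varphi'(t)}_{-2\alpha}\le c(U,T)\big([k-k']+\norm{u-u'}_{C^4}\big),
\]
with constants that depend on $k$ and $k'$ only through $M$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm.uniform}}

We start with the estimate for which the operator norm is indispensable.

\begin{lemma}[Maximum principle]\label{lem.max}
Let $v,e\in C([t_0,t_1];\BUC)$, and suppose that $v$ is a self-adjoint mild solution of $(\partial_t-\Delta+1)v=-\lambda v^p+e$. Then the upper right derivative of $y(t):=\norm{v(t)}_\infty$ is at most $-\lambda y(t)^p+\norm{e(t)}_\infty$. Consequently,
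\[
y(t)\le\min\Big\{y(t_0),\big(\lambda(p-1)(t-t_0)\big)^{-\frac1{p-1}}\Big\}+\big(\lambda^{-1}\norm e_\infty\big)^{\frac1p}.
\]
\end{lemma}

\begin{proof}
Since $(S_r)$ is a strongly continuous contraction semigroup on $\BUC$,
\[
v(t+r)=S_r\big(v(t)-r\lambda v(t)^p+re(t)\big)+o(r).
\]
For small $r$, the odd function $x\mapsto x-r\lambda x^p$ increases on $[-y(t),y(t)]$. The functional calculus gives $\norm{v(t)-r\lambda v(t)^p}_\infty\le y(t)-r\lambda y(t)^p$, which proves the first claim. The second follows by comparison, since either entry of the minimum plus the last term is a supersolution of the scalar inequality.
\end{proof}

For fixed $k$, Picard iteration gives a unique local solution of \eqref{eq.mild}, which is adapted and self-adjoint. The function $v=\varphi-X$ satisfies the hypothesis of Lemma \ref{lem.max} with $\norm{e(t)}_\infty\le c(k)(1+y(t))^{p-1}$. Hence, $\varphi$ is global, and $\varphi$ and $f$ are bounded by constants depending on $k$ and $u$. To remove this dependence, we introduce the \textbf{coarse fields}
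\[
\psi_\ell:=\varphi-X_{<\ell}-G_{<\ell}*f=S_\cdot u+X_{\ge\ell}+(G-G_{<\ell})*f .
\]
They are adapted, and $\psi_{4\ell}=\psi_\ell-X_\ell-G_\ell*f$.

Given $a\ge1$, write
\[
A_\ell:=a\ell^{-\alpha}\qquad\text{and}\qquad\gamma_\ell:=\ell A_\ell^{p-1}=a^{p-1}\ell^\kappa .
\]
Thus, $\gamma_\ell$ measures the strength of the nonlinearity at scale $\ell$ for a field of size $A_\ell$. Summing \eqref{eq.ren} over $m$ gives
\begin{equation}\label{eq.order}
|F_\ell^n[\psi]|_\ell\lesssim\gamma_\ell^{n-1}A_\ell^p\qquad\text{for adapted $\psi$ with }\norm\psi_\ell\le A_\ell .
\end{equation}

\begin{lemma}[Control of the nonlinearity]\label{lem.rem}
There are constants $\gamma_0>0$ and $R$ with the following property. Let $I\subseteq\R_+$ be a closed interval with initial time $s$. Put $I_\ell:=I\cap[s+R\ell,\infty)$ if $s>0$, and $I_\ell:=I$ if $s=0$. Suppose that $\gamma_h\le\gamma_0$ and $\norm{\psi_\ell}_{\ell,I}\le A_\ell$ for all $\ell\le h$. Then
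\begin{equation}\label{eq.f}
|f|_{\ell,I_\ell}\lesssim A_\ell^p\quad(\ell\le h)\qquad\text{and}\qquad|f+\lambda\psi_h^p|_{h,I_h}\lesssim(\gamma_h+a^{-1})A_h^p .
\end{equation}
If $s=0$ and the solution for $(k',u')$ satisfies the same hypothesis, then
\begin{equation}\label{eq.fdiff}
|f-f'|_{\ell,I}\lesssim\big(\mathfrak d+[k-k']\big)A_\ell^p\quad(\ell\le h),\qquad\text{where }\ \mathfrak d:=\sup_{\ell\le h}A_\ell^{-1}\norm{\psi_\ell-\psi'_\ell}_{\ell,I}.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $n_0$ with $n_0\kappa>p\alpha$. Then $N_n=0$ for $n>n_0$. Put
\[
\Pi_\ell:=\sum_{n\le n_0}F_\ell^n,\qquad Z_\ell:=f-\Pi_\ell[\psi_\ell],\qquad\beta_\ell:=\gamma_\ell^{n_0}A_\ell^p .
\]
Both $\beta_\ell$ and $\gamma_\ell$ are constant multiples of positive powers of $\ell$. For fixed $k$ and $u$, we have $\psi_\ell\to\varphi$ uniformly as $\ell\to0$. By Step 4 of the preceding proof, $\norm{Z_\ell}_\infty\to0$. Moreover,
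\[
Z_{4\ell}=Z_\ell+\Xi(\psi_\ell,Z_\ell),\qquad\Xi(\psi,Z):=\Pi_\ell[\psi]-\Pi_{4\ell}\big[\psi-X_\ell-G_\ell*(\Pi_\ell[\psi]+Z)\big].
\]

Let $\psi$ and $Z$ be adapted, with $\norm\psi_\ell\le A_\ell$ and $|Z|_\ell\le A_\ell^p$, and suppose $\gamma_\ell\le1$. In $\Xi(\psi,0)$, attach a factor $\theta^n$ to each $F^n$. The result is a polynomial in $\theta$ of bounded degree. Its coefficients of order at most $n_0$ vanish by \eqref{eq.down}. By \eqref{eq.basic} and \eqref{eq.order}, $\norm{G_\ell*F_\ell^j[\psi]}_\ell\lesssim\gamma_\ell^jA_\ell$, so its coefficient of order $n$ is $O(\gamma_\ell^{n-1}A_\ell^p)$. Also, $\Pi_{4\ell}$ has Lipschitz constant $O(A_\ell^{p-1})$ on balls of radius $O(A_\ell)$. Therefore,
\begin{equation}\label{eq.Xi}
|\Xi(\psi,0)|_{4\ell}\lesssim\beta_\ell\qquad\text{and}\qquad|\Xi(\psi,Z)-\Xi(\psi,0)|_{4\ell}\lesssim\gamma_\ell|Z|_\ell .
\end{equation}

These bounds localize as in Remark \ref{rem.structure}. For $R$ large enough, $r_\ell:=|Z_\ell|_{\ell,I_\ell}$ thus satisfies
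\[
r_{4\ell}\le(1+c\gamma_\ell)r_\ell+c\beta_\ell\qquad\text{whenever }\ell<h\text{ and }r_\ell\le A_\ell^p .
\]
Iterating from a scale $\ell_0$ gives $r_\ell\le c'(r_{\ell_0}+\beta_\ell)$, because $\prod_{\ell\le h}(1+c\gamma_\ell)\lesssim1$. The condition $r_\ell\le A_\ell^p$ persists if $\ell_0$ and $\gamma_0$ are small enough. Letting $\ell_0\to0$, we obtain $r_\ell\le c'\beta_\ell\le A_\ell^p$. Now \eqref{eq.f} follows from \eqref{eq.order}, the identity $F_h^{1,p}[\psi]=-\lambda\psi^p$, and the bound $|F_h^{1,m}[\psi_h]|_{h,I_h}\lesssim a^{m-p}A_h^p$ for $m<p$.

For the last assertion, put $\mathfrak e:=\mathfrak d+[k-k']$. The two expressions in \eqref{eq.Xi} are polynomials in $(\psi,Z,k)$. Apply Remark \ref{rem.poly} on the product of the balls of radii $A_\ell$, $c'\beta_\ell$, and $M$. This gives
\[
|Z_{4\ell}-Z'_{4\ell}|_{4\ell,I}\le(1+c\gamma_\ell)|Z_\ell-Z'_\ell|_{\ell,I}+c\,\mathfrak e\beta_\ell,
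\]
and hence $|Z_\ell-Z'_\ell|_{\ell,I}\lesssim\mathfrak e\beta_\ell$. By the same remark, the terms $\Pi_\ell[\psi_\ell]$ for the two solutions differ by $O(\mathfrak eA_\ell^p)$. This proves \eqref{eq.fdiff}.
\end{proof}

Next, we derive an equation for the coarse field. For a fixed scale $h$, put $v:=\psi_h-X_{\ge h}$. Then $v$ is self-adjoint, $v(0)=u$, and
\begin{equation}\label{eq.v}
(\partial_t-\Delta+1)v=\chi_h*f,\qquad\chi_h:=(\partial_t-\Delta+1)\big((1-\Theta_h)G\big).
\end{equation}
The kernel $\chi_h$ is smooth and supported in $B_h$. It satisfies $\partial_x^b\chi_h=O(h^{-1-d/2-|b|/2})$ and $\int\chi_h=1+O(h)$. Duhamel's formula on $[t-h,t]$ bounds four spatial derivatives of $v(t)$, and \eqref{eq.v} then bounds the time derivatives. We obtain
\begin{equation}\label{eq.Schauder}
\max_{i\le1,\,|b|\le2}h^{i+|b|/2}\norm{\partial_t^i\partial_x^bv(t)}_\infty\lesssim h|f|_{h,[t-2h,t]}+
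\begin{cases}\norm{v(t-h)}_\infty&\text{if }t\ge h,\\ \norm u_{C^4}&\text{if }t<h.\end{cases}
\end{equation}
The other coarse fields are recovered from $v$ by
\begin{equation}\label{eq.recover}
\psi_\ell=v+X_{\ge\ell}+\sum_{\ell\le\ell'<h}G_{\ell'}*f\quad(\ell\le h)\qquad\text{and}\qquad\psi_{4h}=v+X_{\ge4h}-G_h*f .
\end{equation}

\begin{proposition}[Induction on scales]\label{prop.scales}
For every sufficiently small $\gamma>0$, there is a scale $h_*$, independent of $k$ and $u$, with the following property. Put $a(h):=(\gamma h^{-\kappa})^{1/(p-1)}$. Then
\begin{equation}\label{eq.H}
\norm{\psi_\ell}_{\ell,[\Lambda h,\infty)}\le a(h)\,\ell^{-\alpha}\qquad\text{for all }\ell\le h
\end{equation}
in each of the following cases:
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item $\Lambda=\gamma^{-3}$ and $h\le h_*$;
\item $\Lambda=0$, $h\le h_*$, and $\norm u_{C^4}\le h^{-\alpha}$.
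\end{enumerate}
\end{proposition}

\begin{proof}
Since $f$ is bounded, the left side of \eqref{eq.H} is at most $c(k,u)$ for all $\ell\le h$. Thus, \eqref{eq.H} holds when $h$ is small enough in terms of $k$ and $u$. We show that if it holds for a scale $h<h_*$, then it holds for $4h$.

Take $a=a(h)$, $A:=A_h$, and $s:=\Lambda h$. Note that $\gamma_h=hA^{p-1}=\gamma$. The implicit constants below do not depend on $\gamma$. Lemma \ref{lem.rem} applies with $I=[s,\infty)$. We also have $\norm{X_{\ge h}}_h\lesssim A/a$, so $\norm{v(t)}_\infty\lesssim A$ for $t\ge s$.

Consider case (a). By \eqref{eq.f}, $\chi_h*f=O(A^p)$ for $t\ge s+(R+1)h$. Apply Duhamel's formula over a time interval of length $r:=h/\gamma=A^{1-p}$. For $t\ge s+(R+1)h+r$, this gives
\[
\sqrt h\,\norm{\nabla v(t)}_\infty\lesssim\sqrt h\,\big(r^{-1/2}A+r^{1/2}A^p\big)=2\sqrt\gamma A .
\]
For such $t$ and $0\le t'-t\le h$, another application gives
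\[
\norm{v(t')-v(t)}_\infty\lesssim\sqrt h\,\norm{\nabla v(t)}_\infty+hA+hA^p\lesssim\sqrt\gamma A .
\]
Put $s_1:=s+(R+2)h+r$. If the time coordinate of $z$ is at least $s_1$, then $\psi_h$ differs from $v(z)$ by $O((\sqrt\gamma+a^{-1})A)$ on $z-B_h$. Together with \eqref{eq.f}, this shows that
\[
e:=\chi_h*f+\lambda v^p=\chi_h*(f+\lambda\psi_h^p)-\lambda(\chi_h*\psi_h^p-v^p)
\]
satisfies
\begin{equation}\label{eq.e}
\norm{e(t)}_\infty\lesssim(\sqrt\gamma+a^{-1})A^p\qquad(t\ge s_1).
\end{equation}
Put $\vartheta:=\gamma^{1/(2p)}+a^{-1/p}$. Lemma \ref{lem.max} yields $\norm{v(t)}_\infty\lesssim\vartheta A$ for $t\ge s_1+h/\gamma^2$. For small $\gamma$, we have $s_1+h/\gamma^2+4h\le4\Lambda h$, so \eqref{eq.Schauder} gives
\begin{equation}\label{eq.vsmall}
\norm v_{h,[4\Lambda h,\infty)}\lesssim\vartheta A .
\end{equation}

In case (b), \eqref{eq.f} holds on all of $\R_+$, and $\norm u_{C^4}\le A/a$. When $t<r$, start Duhamel's formula at time zero. This gives $\sqrt h\,\norm{\nabla v(t)}_\infty\lesssim(\sqrt\gamma+a^{-1})A$ for all $t\ge0$, and hence \eqref{eq.e} with $s_1=h$. On $[0,h]$, we have $\norm v_\infty\lesssim(a^{-1}+\gamma)A$. Lemma \ref{lem.max} and \eqref{eq.Schauder} again give \eqref{eq.vsmall}.

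In both cases, \eqref{eq.basic} and \eqref{eq.f} give $\norm{G_{\ell'}*f}_{\ell',[4\Lambda h,\infty)}\lesssim\gamma_{\ell'}A_{\ell'}$ for $\ell'\le h$. By \eqref{eq.recover},
\[
\norm{\psi_\ell}_{\ell,[4\Lambda h,\infty)}\lesssim\vartheta A_\ell\qquad(\ell\le4h).
\]
Choose $\gamma$ small, and then choose $h_*$ so small that $a(h)$ is large for $h\le h_*$. The last bound is then at most $A_\ell/4\le a(4h)\ell^{-\alpha}$, which closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.uniform}]
We first pass from coarse fields to the norm of $\mathcal C^{-2\alpha}$. For $\ell'<\ell$, Young's inequality and the support condition give $\norm{S_\ell k_{\ell'}}_{L^2}\lesssim(\ell'/\ell)^{d/4}\norm{k_{\ell'}}_{L^2}$. Since $\alpha<(d+2)/12\le d/4$, summation yields $\norm{S_\ell X_{<\ell}(t)}_\infty\lesssim[k]\ell^{-\alpha}$. Also, $0\le S_\ell G_{<\ell}(t,x)\le1_{[0,\ell]}(t)\,G(t+\ell,x)$. Summing the supremum of this kernel over $\ell$-cells, we obtain
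\begin{equation}\label{eq.Besov}
\norm{S_\ell\varphi(t)}_\infty\lesssim\norm{\psi_\ell(t)}_\infty+[k]\ell^{-\alpha}+\ell|f|_{\ell,[t-\ell,t]}.
\end{equation}
The same linear estimate holds for the difference of two solutions.

(i) Given $t>0$, let $h$ be the largest scale with $h\le h_*$ and $2\gamma^{-3}h\le t$, and take $a=a(h)$. By Proposition \ref{prop.scales}(a) and \eqref{eq.f}, the right side of \eqref{eq.Besov} is $O(A_\ell)$ for every $\ell\le h$. Since $\norm{S_r\varphi(t)}_\infty$ decreases in $r$,
\[
\norm{\varphi(t)}_{-2\alpha}\lesssim A_h=(\gamma/h)^{1/(p-1)}\lesssim1+t^{-1/(p-1)}.
\]

(ii) Fix $h\le h_*$ with $U\le h^{-\alpha}$, and take $a=a(h)$. Proposition \ref{prop.scales}(b) applies to both solutions, and the argument for (i) bounds them on $\R_+$. Let $\mathfrak d(T)\le2$ be the quantity in \eqref{eq.fdiff} for $I=[0,T]$, and set $\mathfrak d(T):=0$ for $T<0$. Put $\mathfrak e_0:=[k-k']+\norm{u-u'}_{C^4}$. Apply \eqref{eq.Schauder} and \eqref{eq.recover} to the difference of the solutions, and use \eqref{eq.fdiff}. The result is
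\[
\mathfrak d(T)\lesssim\mathfrak d(T-h)+\mathfrak e_0+\gamma\,\mathfrak d(T),
\]
with a constant independent of $\gamma$. We may assume that $\gamma$ was chosen small enough for the last term to be absorbed. Iteration gives $\mathfrak d(T)\le c(U,T)\mathfrak e_0$. The claim now follows from \eqref{eq.fdiff} and the difference form of \eqref{eq.Besov}.
\end{proof}

\section{Examples}\label{s.examples}

\subsection{Mollified kernels}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $K^\varepsilon:=\rho_\varepsilon*K$. The kernel $K$ is integrable by \eqref{eq.subcritical}. Place derivatives on $\rho_\varepsilon$ when $|z|\lesssim\sqrt\varepsilon$, and on $K$ otherwise. This shows that $K^\varepsilon$ satisfies the bounds of Assumption \ref{ass}, uniformly in $\varepsilon$, with $|z|+\sqrt\varepsilon$ in place of $|z|$.

Let $\ell_\varepsilon\in\D$ satisfy $\varepsilon\le\ell_\varepsilon<4\varepsilon$, and define
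\[
k^\varepsilon_\ell:=\begin{cases}
(1-\Theta_1)K^\varepsilon&\text{if }\ell=1,\\
(\Theta_{4\ell}-\Theta_\ell)K^\varepsilon&\text{if }\ell_\varepsilon<\ell<1,\\
\Theta_{4\ell}K^\varepsilon&\text{if }\ell=\ell_\varepsilon,\\
0&\text{if }\ell<\ell_\varepsilon .
\end{cases}
\]
Then $k^\varepsilon\in\cK$ and $\sum_\ell k^\varepsilon_\ell=K^\varepsilon$. The contribution of the scale $\ell$ to $[k^\varepsilon]$ is $O(\ell^{\alpha-\alpha_0})$, uniformly in $\varepsilon$. For fixed $\ell$, the function $k^\varepsilon_\ell$ and its derivatives converge in $L^2$ to limits independent of $\rho$. Since $\alpha>\alpha_0$, the family $(k^\varepsilon)$ is bounded and Cauchy for $[\,\cdot\,]$ as $\varepsilon\to0$. For the same reason, the distance between the families arising from two mollifiers tends to zero.

Let $C^\varepsilon$ be the sum of the counterterms that Theorem \ref{thm.ren} assigns to $k^\varepsilon$. Their construction does not involve $M$. Equation \eqref{eq.mild} is then the mild form of \eqref{eq.main}, and every assertion follows from Theorem \ref{thm.uniform}.
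\end{proof}

\subsection{Fractional dimensions}

\begin{example}\label{ex.fractional}
For $\delta\ge0$, let
\[
K(t,x):=\frac{t^{\delta/4}}{\Gamma(1+\delta/4)}\,G(t,x),
\]
the kernel of $(\partial_t-\Delta+1)^{-1-\delta/4}$. It satisfies the bounds of Assumption \ref{ass} with $\alpha_0=(d-\delta-2)/4$, the exponent that white noise would have in dimension $d-\delta$. Condition \eqref{eq.subcritical} holds for all $\delta>0$ when $(d,p)=(4,3)$ or $(d,p)=(3,5)$. These are the $\Phi^4_{4-\delta}$ and $\Phi^6_{3-\delta}$ equations. It also holds with $\delta=0$ when $(d,p)=(3,3)$, and for all odd $p$ when $d\le2$.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm.main} to Example \ref{ex.fractional} with $(d,p)=(4,3)$. The counterterms have degree one. By Lemma \ref{lem.contract}(ii), they are combinations of maps $v\mapsto\E_\fh[w_0vw_1]$ in which each $e_j$ that occurs does so exactly twice. Suppose that these pairs cross one another $r$ times and that $j$ of them have one end on each side of $v$. By the Wick formula, the map is then $q^r\Delta_q^j$.
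\end{proof}

\appendix
\section{Proof of Theorem \ref{thm.Kh}}\label{app}

Let $P_n:=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\sigma$, and let $P_n'$ be the same sum restricted to permutations fixing $1$. We use the following inequalities, the upper one due to Bo\.zejko--Speicher \cite{BS} and the lower one to Bo\.zejko \cite{Boz98}. There is a $w_q>0$, independent of $n$, such that
\begin{equation}\label{eq.Boz}
w_qP_n'\le P_n\le(1-|q|)^{-1}P_n'
\end{equation}
as operators on the $n$th tensor power of any Hilbert space. Such tensor powers contain the regular representation of $S_n$, so \eqref{eq.Boz} holds in every unitary representation.

Put $\fm:=\fh\ominus\fk$. A \emph{word} is an elementary tensor each of whose letters lies in $\fk$ or in $\fm$. Let $\cF^i\subseteq\cF_q(\fh)$ be the closed span of the words that have at least one letter in $\fm$ and whose leftmost such letter lies in $\fh^i$.

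\textbf{Step 1:} \emph{Show that}
\begin{equation}\label{eq.Bessel}
\Big\|\sum_i\eta_i\Big\|^2\le c_q^2\sum_i\norm{\eta_i}^2\quad(\eta_i\in\cF^i),\qquad\text{where }c_q^2:=\frac1{w_q(1-|q|)}.
\end{equation}
Words with different numbers of letters in $\fm$ are orthogonal. We may therefore assume that each $\eta_i$ is a finite combination of words with exactly $n\ge1$ such letters.

Choose unit vectors $b_0,b_1\in\R^2$ with $\langle b_0,b_1\rangle=q$, and put $b^{(r)}:=b_1^{\otimes r}\otimes b_0^{\otimes(n-r)}$ for $0\le r\le n$. Suppose that a word $w$ has letters $g_1,\dots,g_n$ in $\fm$ and $f_1,\dots,f_l$ in $\fk$, each list read from left to right. Let $r_j$ be the number of letters in $\fm$ to the left of $f_j$. Define a linear map $V$ by
\[
Vw:=(g_1\otimes\dots\otimes g_n)\otimes\big((f_1\otimes b^{(r_1)})\otimes\dots\otimes(f_l\otimes b^{(r_l)})\big)\in\fm_{\mathbb C}^{\otimes n}\otimes\cF_q\big(\fk\otimes(\R^2)^{\otimes n}\big).
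\]
The first factor carries the ordinary inner product. Let $S_n$ act unitarily on this space by permuting the factors of $\fm_{\mathbb C}^{\otimes n}$ and of $(\R^2)^{\otimes n}$ simultaneously. We claim that
\begin{equation}\label{eq.Gram}
\langle w,w'\rangle=\langle Vw,P_nVw'\rangle .
\end{equation}
Indeed, a matching of the letters of $w$ with those of $w'$ contributes to the left side only if it consists of a matching $\sigma\in S_n$ of the letters in $\fm$ and a matching $\pi$ of the letters in $\fk$. Its inversions are those of $\sigma$, those of $\pi$, and the mixed ones. The letters $f_j$ and $g_i$ form a mixed inversion when exactly one of the conditions $i\le r_j$ and $\sigma(i)\le r'_{\pi(j)}$ holds. The weight of all mixed inversions involving $f_j$ is thus the inner product of $b^{(r_j)}$ with the permutation of $b^{(r'_{\pi(j)})}$ by $\sigma$. Summing over $\pi$ and then over $\sigma$ gives \eqref{eq.Gram}.

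The first tensor factor of $V\eta_i$ lies in $\fh^i_{\mathbb C}$, and $P_n'$ does not move that factor. Hence, $\langle V\eta_i,P_n'V\eta_j\rangle=0$ for $i\ne j$. By \eqref{eq.Boz} and \eqref{eq.Gram},
\[
\Big\|\sum_i\eta_i\Big\|^2\le\frac1{1-|q|}\sum_i\langle V\eta_i,P_n'V\eta_i\rangle\le c_q^2\sum_i\norm{\eta_i}^2 .
\]

\textbf{Step 2:} \emph{Decompose according to the change in particle number.} Let $U_t$ be the unitary on $\cF_q(\fh)$ that multiplies a word with $n$ letters in $\fm$ by $e^{\mathrm int}$. Put
\[
y_i^{(j)}:=\frac1{2\pi}\int_0^{2\pi}e^{-\mathrm ijt}\,U_ty_iU_t^*\,dt,
\]
so that $\norm{y_i^{(j)}}\le\norm{y_i}$. Since $y_i=y_i-\E_\fk y_i$, it is a norm limit of combinations of Wick words having between $1$ and $L$ letters in $\fh^i$ and all other letters in $\fk$. In particular, $y_i=\sum_{|j|\le L}y_i^{(j)}$.

Expand such a Wick word with its creation operators on the left. A term that changes the number of letters in $\fm$ by $j\ge0$ must create at least one letter from $\fh^i$. The letters it creates are placed to the left of all others, so its range lies in $\cF^i$. Thus, $y_i^{(j)}$ has range in $\cF^i$ when $j\ge0$, and \eqref{eq.Bessel} gives
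\[
\Big\|\sum_iy_i^{(j)}\Big\|\le c_q\Big(\sum_i\norm{y_i}^2\Big)^{1/2}.
\]
The same bound holds for $j<0$, because $(y_i^{(j)})^*=(y_i^*)^{(-j)}$ and the operators $y_i^*$ satisfy the same hypotheses. Summing over $|j|\le L$ completes the proof. \qed

\end{document}
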